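\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\fine}{end}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Proj}{Proj}
\newcommand\PP{{\mathbb P}}
\newcommand\OO{{\mathcal O}}
\newcommand\II{{\mathcal I}}
\newcommand\VV{{\mathcal V}}
\newcommand\mm{{\mathfrak m}}
\newcommand\nn{{\mathfrak n}}
\newcommand\qq{{\mathfrak q}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}

\begin{document}
\noindent
{\Large The regularity of projective varieties and the golden ratio}

\bigskip
\noindent
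\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small {\bf Abstract}\\
We prove that a reduced projective scheme of pure dimension $m$ and degree $e$, in any codimension and any characteristic, has Castelnuovo-Mumford regularity at most $(Ce)^{F_{m+1}}$. Here $C$ is an absolute constant and $F_m$ is the $m$-th Fibonacci number. In every positive characteristic we construct integral varieties whose regularity has order at least $e^{F_m}$. Thus the best exponent in a characteristic-free bound by a power of the degree lies between two consecutive Fibonacci numbers, and its growth rate is the golden ratio.}

\section*{Introduction}
The Castelnuovo-Mumford regularity controls the degrees of the equations and syzygies of a projective scheme, and one would like to bound it by the simplest data available. For an ideal generated in degree $\leq d$ in $n$ variables, Caviglia and Sbarra \cite{CS} proved the bound $(2d)^{2^{n-2}}$ over any field, answering a question of Bayer and Mumford \cite{BaM}. For a variety $X$ the natural data are the degree $e$ and the dimension $m$. Eisenbud and Goto \cite{EG} conjectured a bound which is linear in $e$. This holds for curves \cite{GLP}, but McCullough and Peeva \cite{MP} showed that no polynomial in $e$ works in all dimensions, and the conjecture fails already for surfaces \cite{HK}. It remains to find out what should replace it.

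Kleiman \cite{K} proved that the regularity of a reduced equidimensional scheme is bounded in terms of $e$ and $m$. Rossi, Trung and Valla \cite{RTV} gave an algebraic proof and raised the problem of the size of the bound. The best general estimate we know of is due to Hoa \cite{H}. For fixed $m$ it gives
\begin{equation}\tag{A}\label{old}
\reg(X)=O\big(e^{2^m}\big).
\end{equation}
So, over a given algebraically closed field $K$, we may define $\kappa_m$ to be the infimum of the numbers $\kappa$ such that $\reg(X)=O(e^\kappa)$ for all integral $X$ of dimension $m$. Choe \cite{Ch} proved that $\kappa_m\geq\lfloor (m+1)/2\rfloor$. Exponential growth, at the rate $\sqrt2$, can be obtained by applying the constructions of \cite{MP} and \cite{Mc} to Yap's version \cite{Y} of the ideals of Mayr and Meyer \cite{MaMe}.

Our purpose is to determine the growth rate of the best characteristic-free bound. Let $F_1=F_2=1$ and $F_{m+1}=F_m+F_{m-1}$. We show that there is an absolute constant $C$ such that every reduced equidimensional $X$ satisfies
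\begin{equation}\tag{B}\label{new}
\reg(X)\leq (Ce)^{F_{m+1}}.
\end{equation}
We also show that in every positive characteristic
\begin{equation}\tag{C}\label{both}
F_m\leq\kappa_m\leq F_{m+1},\qquad\text{and so}\qquad \lim_{m\to\infty}\kappa_m^{1/m}=\frac{1+\sqrt5}{2}.
\end{equation}
We do not determine where $\kappa_m$ lies in this interval. Our examples use the Frobenius map, and in characteristic $0$ we do not know whether the growth rate in \eqref{new} is attained.

The usual induction on hyperplane sections goes back to Mumford \cite{Mu}, and a form of it is used in \cite{CS}. It bounds the regularity by the product of the regularities of all the successive linear sections, so that the exponent doubles at each step. We show that the largest factor of this product is not needed. To do so we consider all the members of a general pencil of hyperplanes, including the special ones.

The paper has two sections. In the first we prove \eqref{new} (Theorem \ref{upper}). In the second we construct ideals with large regularity and turn them into varieties, keeping the degree linear in the degree of the generators (Theorem \ref{lower}). Together these give \eqref{both} (Corollary \ref{golden}).

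\section{Bounds in terms of degree and dimension}
Throughout, $K$ is algebraically closed. We write $\lambda$ for length and $\fine(W)$ for the top degree of a graded module of finite length. The regularity of $X\subset\PP^N$ is that of its saturated ideal. Thus $\reg(X)\leq r$ iff $H^i(\II_X(k))=0$ for all $i\geq1$ and $k\geq r-i$.

Fix $e\geq2$. Let $\VV_m$ be the class of reduced closed subschemes $X\subset\PP^N$ of pure dimension $m$ and degree $\leq e$, where $N\geq m+2$ is arbitrary. The condition on $N$ can always be met by enlarging the ambient space. We set
\begin{gather*}
r_m=\sup_{X\in\VV_m}\reg(X),\qquad
w_m=\sup\{h^i(\II_X(k)) : X\in\VV_m,\ i\geq1,\ k\geq-1\},\\
W_X=\bigoplus_{k\geq0}H^1(\II_X(k)).
\end{gather*}
A finite scheme $Z$ of length $\leq e$ has $h^1(\II_Z(k))\leq e$ for all $k$, with vanishing for $k\geq e-1$. In particular $r_0,w_0\leq e$. If $m\geq1$, a general hyperplane section of $X\in\VV_m$ belongs to $\VV_{m-1}$ by Bertini's theorem (\cite{FOV}, Corollary 3.4.14). In this case we also have $H^1(\II_X(-1))=H^0(\OO_X(-1))=0$. We begin with the standard part of the induction.

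\begin{lemma}\label{standard}
Let $m\geq1$. Then $w_m\leq r_{m-1}w_{m-1}$, and every $X\in\VV_m$ satisfies $\reg(X)\leq\max\{r_{m-1},\fine(W_X)+2\}$.
\end{lemma}
\begin{proof}
Let $Y$ be a general hyperplane section. The exact sequences $0\to\II_X(j-1)\to\II_X(j)\to\II_Y(j)\to0$ give, for $k\geq-1$ and $i\geq2$,
$$h^1(\II_X(k))\leq\sum_{0\leq j\leq k}h^1(\II_Y(j)),\qquad h^i(\II_X(k))\leq\sum_{j>k}h^{i-1}(\II_Y(j)).$$
Each sum has at most $r_{m-1}$ non-zero terms. The second has none if $k\geq r_{m-1}-i$.
\end{proof}

The next lemma is our means of bounding $\fine(W_X)$. Note that the size of $W$ enters only through a square root.

\begin{lemma}\label{net}
Let $W$ be a graded module of finite length over $B=K[u,v,x]$, with $\dim W_k\leq w$ for all $k$. Assume that
\begin{itemize}
\item[(i)] $\fine(W/lW)\leq\alpha$ for every non-zero $l\in\langle u,v\rangle$;
\item[(ii)] $\lambda(W/(u,l)W)\leq\beta$ for every non-zero $l\in\langle v,x\rangle$.
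\end{itemize}
Then $\fine(W)\leq\alpha+2+\max\{4\beta,\sqrt{8w}\}$.
\end{lemma}
\begin{proof}
Let $W\neq0$ and $r=\fine(W)$. It suffices to show that every integer $t\geq0$ with $2t<r-\alpha$ satisfies $t\leq\max\{2\beta,\sqrt{2w}\}$. Choose a non-zero element of degree $-r$ in the graded dual $W^\vee$, and let $\fa$ be its annihilator. Then $(B/\fa)_j$ embeds in $(W_{r-j})^\vee$, and (i) implies:
\begin{equation}\label{inj}
\text{every non-zero $l\in\langle u,v\rangle$ is injective on $(B/\fa)_j$ for $j\leq2t$.}
\end{equation}
If $\fa_t=0$, then $\binom{t+2}{2}\leq w$ and we are done. Otherwise let $f$ be the greatest common divisor of the forms in $\fa_t$, and let $\delta\leq t$ be its degree.

We claim that $f\in\fa$. This is clear if $\delta=t$. If $\delta<t$, the cyclic module $Q=f\cdot(B/\fa)$ is killed by two coprime forms of degree $t-\delta$. Hence a general linear form maps $Q_{2t}$ onto $Q_{2t+1}$. By \eqref{inj}, every non-zero member of $\langle u,v\rangle$ is then an isomorphism $Q_{2t}\to Q_{2t+1}$. This forces $Q_{2t}=0$, since otherwise the determinant would have a zero on the pencil. Thus $u^{2t-\delta}f\in\fa$, and \eqref{inj} gives the claim.

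It follows that $\delta\geq1$ and $\fa_t=fB_{t-\delta}$, so that
$$\dim(B/\fa)_t=\binom{t+2}{2}-\binom{t-\delta+2}{2}\geq\frac{\delta t}{2}.$$
Moreover $u\nmid f$, for otherwise $f/u\in\fa$ by \eqref{inj}, contrary to the choice of $f$. So $f$ is congruent modulo $u$ to a product of non-zero forms $l_1,\dots,l_\delta\in\langle v,x\rangle$. The $K[u]$-module $W/fW$ therefore has
$$\lambda(W/(u,f)W)\leq\sum_i\lambda(W/(u,l_i)W)\leq\delta\beta$$
generators, and each of its graded pieces has dimension $\leq\delta\beta$. Since $f$ kills $B/\fa$, the space $(B/\fa)_t$ embeds in the dual of $(W/fW)_{r-t}$. Hence $t\leq2\beta$.
\end{proof}

To verify (i) and (ii) we must deal with hyperplane sections which have embedded points. We use two elementary facts. The first comes from Kronecker's theory of pencils.

\begin{lemma}\label{kron}
Let $x,y$ be commuting endomorphisms of a finite-dimensional vector space $H$, with $\rank(x+cy)\leq\rank(x)$ for all $c\in K$. Then
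$$\sum_{j\geq1}\dim y^j(\ker x)\leq\dim H.$$
\end{lemma}
\begin{proof}
Write the kernel of $t_0x+t_1y\colon H\otimes\OO_{\PP^1}\to H\otimes\OO_{\PP^1}(1)$ as $\bigoplus_i\OO(-a_i)$, with $a_i\geq0$. The image has degree $\sum a_i$, so $\sum a_i\leq\dim H$. The rank is constant near $(1:0)$, so the fibre of the kernel at this point is $\ker x$.

A summand $\OO(-a)$ is given by vectors $h_0,\dots,h_a$ with $xh_0=0$, $yh_{j-1}=-xh_j$ and $yh_a=0$. These relations give $y^{a+1}h_0=(-x)^ayh_a=0$. The vectors $h_0$ of the various summands form a basis of $\ker x$. Hence $\dim y^j(\ker x)\leq\#\{i:a_i\geq j\}$, and we sum over $j$.
\end{proof}

\begin{lemma}\label{loewy}
Let $T\neq0$ be a module of finite length over $K[y_1,\dots,y_N]$ which is killed by $y_1^e,\dots,y_N^e$. Then $(y_1,\dots,y_N)^jT=0$ for $j>e\log\lambda(T)/\log e$.
\end{lemma}
\begin{proof}
Let $0\neq\xi\in T$, and let $y^a$ be the largest monomial in the degree lexicographic order with $y^a\xi\neq0$. The elements $y^b\xi$ with $y^b\mid y^a$ are linearly independent: if $y^b$ were the least monomial in a relation, multiplication by $y^{a-b}$ would give $y^a\xi=0$. Since $0\leq a_i<e$, concavity of the logarithm gives $a_i+1\geq e^{a_i/e}$. Thus $\lambda(T)\geq\prod(a_i+1)\geq e^{|a|/e}$.
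\end{proof}

We set $\alpha_0=\alpha_1=e$, $\beta_0=2e$ and $\beta_1=e^2$. For $n\geq2$, when $r_{n-1}$ and $w_{n-1}$ are finite, we set
\begin{gather*}
\theta_n=2nw_{n-1},\qquad \rho_n=\lfloor e\log\theta_n/\log e\rfloor,\\
\alpha_n=r_{n-1}+\theta_n,\qquad \beta_n=2\theta_n(r_{n-1}+\rho_n)+n^2w_n.
\end{gather*}

\begin{proposition}\label{pencil}
Let $Y\in\VV_n$. Then every non-zero member $x$ of a general pencil of linear forms satisfies
$$\fine(W_Y/xW_Y)\leq\alpha_n\qquad\text{and}\qquad\lambda(W_Y/xW_Y)\leq\beta_n.$$
\end{proposition}
\begin{proof}
If $n=0$, then $W_Y$ is a quotient of $\bigoplus_{k\geq0}H^0(\OO_Y(k))$ which vanishes in degrees $\geq e-1$. Each $x$ vanishes at no more than one point of $Y$, so $W_Y/xW_Y$ has dimension $\leq1$ in each positive degree. This proves the case $n=0$.

Let $n\geq1$. No member of the pencil vanishes on a component of $Y$. Setting $Y'=Y\cap\{x=0\}$, we obtain an inclusion $W_Y/xW_Y\subseteq W_{Y'}$. For $n=1$ the scheme $Y'$ is finite of length $\leq e$, and we are done. From now on $n\geq2$.

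\medskip\noindent{\em The choice of the pencil.} For a closed point $P$, let $H_P=H^1_P(\OO_Y)$. Let $\Sigma\subset Y$ be finite. The scheme $Y\setminus\Sigma$ is reduced and covered by complete curves, so $\OO(-1)$ has no non-zero section on it. Hence $\bigoplus_{P\in\Sigma}H_P$ embeds in $H^1(\OO_Y(-1))=H^2(\II_Y(-1))$. It follows that $\lambda(H_P)\leq w_n$, and that $H_P\neq0$ for only finitely many points, which we call special.

A general pencil has the following properties. It cuts $Y$, by a regular sequence, in a reduced scheme which contains no special point. No member contains two special points. The member through a special point $P$ acts on $H_P$ with the largest rank among the linear forms vanishing at $P$. Here a linear form acts after division by a fixed one which does not vanish at $P$.

\medskip\noindent{\em The nilradical of $Y'$.} Let $x,x'$ be a basis of the pencil. At a point of $Y'$ where $x'$ vanishes, $x'$ is a non-zerodivisor with reduced quotient, so $Y'$ is reduced there. The support of the nilradical $T$ of $\OO_{Y'}$ thus misses a hyperplane, and is finite. As $Y''=Y'_{\rm red}$ has pure dimension $n-1\geq1$, we get
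$$T_P=H^0_P(\OO_{Y'})\simeq(0:_{H_P}x).$$
In particular $T$ is zero or is supported at a single special point.

We have $Y''\in\VV_{n-1}$, and $Y'$ has the Hilbert polynomial of a general hyperplane section. Every $Z\in\VV_{n-1}$ satisfies $|\chi(\OO_Z(-1))|\leq nw_{n-1}$. Therefore $\lambda(T)\leq\theta_n$.

Put $r=r_{n-1}$. If $T=0$, then $W_{Y'}$ vanishes in degrees $\geq r$ and has length $\leq rw_{n-1}$, which is enough. So let $T$ be supported at $P$.

\medskip\noindent{\em The estimate.} Choose a finite linear projection $(z_0:\dots:z_n)\colon Y\to\PP^n$ which sends $P$ to $(1:0:\dots:0)$, and set $z_0=1$. Let $\mm$ be the maximal ideal of $\OO_{Y,P}$ and let $\nn=(z_1,\dots,z_n)$. Consider the sequence $0\to\II_{Y'}\to\II_{Y''}\to T\to0$, and let $V_k\subseteq T$ be the image of $H^0(\II_{Y''}(k))$. We have
$$h^1(\II_{Y'}(k))\leq2\theta_n\ \text{ for }k\geq0,\qquad h^1(\II_{Y'}(k))=\dim T/V_k\ \text{ for }k\geq r.$$
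The space $V_r$ generates the module $T$, and affine linear functions map $V_k$ into $V_{k+1}$. Hence $V_{r+j}+\mm^{j+1}T=T$ for $j\geq0$. Since $\mm^{\theta_n}T=0$, the first assertion follows.

Every linear form $y$ satisfies on $Y$ a monic equation of degree $\leq e$ over $K[z_0,\dots,z_n]$, namely the equation of the image of $Y$ under $(z_0:\dots:z_n:y)$. If $y(P)=0$, this gives $y^e\in\nn$. By Lemma \ref{loewy}, $\mm^{\rho_n+1}$ kills $T/\nn T$. Thus $V_{r+\rho_n}+\nn T=T$, and by induction $V_{r+\rho_n+j}+\nn^{j+1}T=T$. Consequently
$$\lambda(W_{Y'})\leq2\theta_n(r+\rho_n)+\sum_{j\geq1}\lambda(\nn^jT).$$
Finally $\nn^jT\subseteq\sum_{i=1}^nz_i^{\lceil j/n\rceil}T$. We apply Lemma \ref{kron} to the endomorphisms $x$ and $z_i$ of $H_P$, and find that the last sum is at most $n^2\lambda(H_P)\leq n^2w_n$.
\end{proof}

\begin{theorem}\label{upper}
There is an absolute constant $C$ with the following property. If $X\subset\PP^N$ is reduced, of pure dimension $m$ and degree $\leq e$, then
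$$\reg(X)\leq(Ce)^{F_{m+1}}.$$
Moreover $h^i(\II_X(k))\leq(Ce)^{F_{m+2}}$ for all $i\geq1$ and $k\geq-1$.
\end{theorem}
\begin{proof}
We argue by induction on $m$. Let $m\geq1$ and $X\in\VV_m$. Choose a general linear form $u$, put $Y=X\cap\{u=0\}$, and then choose general forms $v,x$. Proposition \ref{pencil} applies to $X$ with the pencil $\langle u,v\rangle$, and to $Y$ with the pencil $\langle v,x\rangle$.

For a module $Q$ of finite length, $\lambda(Q/lQ)=\lambda(0:_Ql)$, and this number does not increase on passing to a submodule. Since $W_X/uW_X\subseteq W_Y$, Lemma \ref{net} applies to $W_X$ with $\alpha=\alpha_m$ and $\beta=\beta_{m-1}$. Together with Lemma \ref{standard} it gives
\begin{equation}\label{rec}
r_m\leq\alpha_m+4+\max\{4\beta_{m-1},\sqrt{8w_m}\},\qquad w_m\leq r_{m-1}w_{m-1}.
\end{equation}

We look for an increasing sequence $c_m\geq2$, independent of $e$ and $K$, such that $r_m$ and $w_{m-1}$ are at most $c_me^{F_{m+1}}$. For $m=1,2$ such numbers exist by \eqref{rec}. For $m\geq3$ we use $\sqrt{8w_m}\leq2(r_{m-1}+w_{m-1})$ and $w_{m-1}\leq r_{m-2}w_{m-2}$, and obtain
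$$r_m\leq3r_{m-1}+Am^2w_{m-2}\Big(r_{m-2}+e\,\frac{\log(2mw_{m-2})}{\log e}\Big)$$
with an absolute constant $A$. The quotient of logarithms is at most $F_m+\log_2(2mc_{m-1})$. So, after enlarging $A$, we may take $c_m=A^mc_{m-1}c_{m-2}\log_2c_{m-1}$. The numbers $\gamma_m=\log_2c_m$ satisfy
$$\gamma_m=\gamma_{m-1}+\gamma_{m-2}+\log_2\gamma_{m-1}+m\log_2A.$$
This first gives $\gamma_m=O(3^m)$, so the last two terms are $O(m)$. As $\sum m/F_m$ converges, we conclude that $\gamma_m=O(F_m)$, which proves the theorem.
\end{proof}

\section{Varieties of large regularity}
We first show, in any characteristic, that an ideal in $m+1$ variables gives an integral variety of dimension $m$ with larger regularity.

\begin{proposition}\label{transfer}
Let $m\geq2$, and let $J\subset S=K[z_0,\dots,z_m]$ be generated by non-zero forms $g_1,\dots,g_n$ of degree $D\geq1$. Assume that $\reg(S/J)\geq D+m+1$. Then there is an integral projective variety $X$ of dimension $m$ with
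$$\deg X\leq2n(2mD+1)\qquad\text{and}\qquad\reg(X)\geq\reg(S/J)+2.$$
\end{proposition}
\begin{proof}
Choose distinct $t_1,\dots,t_n\in K$ and put $\pi=\prod(t-t_i)$. Let $G_0\in K[t]_{<2n}\otimes J_D$ be congruent to $g_i$ modulo $(t-t_i)^2$ for all $i$. The hypothesis implies $J_D\neq S_D$. As $m\geq2$, there is an irreducible form $h\in S_D\setminus J_D$. Set $G=G_0+\pi^2h$.

The polynomial $G$ is irreducible. Indeed, it is homogeneous in the $z_j$ and its leading coefficient in $t$ is $h$, so a proper factorization would have a factor in $K[t]$. But $G(t_i)=g_i\neq0$, and $G(t_0)\notin J_D$ for any other $t_0\in K$.

Consider the subring
$$U=\Big\{f\in K[t] : f(t_1)=\dots=f(t_n),\ \sum_if'(t_i)=0\Big\},$$
which contains $\pi^2K[t]$. Let $R\subseteq\tilde R$ be the subrings of the domain $S[t]/(G)$ whose pieces of degree $k$ are the images of $U_{\leq4nk}\otimes S_k$ and $K[t]_{\leq4nk}\otimes S_k$ respectively. For $k\geq1$ the space $(U_{\leq4n})^k$ contains $U_{\leq4n}$. It also contains $\pi^{2j}t^i$ for $1\leq j\leq k$ and $0\leq i\leq2nj$, and these polynomials have all degrees from $2n$ to $4nk$. Hence $(U_{\leq4n})^k=U_{\leq4nk}$, and $R$ is a standard graded domain containing $S$. We let $X=\Proj R$.

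The map $f\mapsto\big((f(t_i))_i,\sum f'(t_i)\big)$ identifies $K[t]/U$ with the direct sum of $K^n/K(1,\dots,1)$ and $K$. It sends $Gf$, for $f\in S[t]$, to $\big((g_if(t_i))_i,\sum g_if'(t_i)\big)$. The values $f(t_i)$ and $f'(t_i)$ can be prescribed freely with $\deg_tf<2n$. Thus there is an isomorphism of graded $S$-modules
\begin{equation}\label{quot}
\tilde R/R\simeq(M\oplus S/J)_{\geq1},\qquad\text{where}\quad M=\Big(\bigoplus_iS/(g_i)\Big)\Big/S\cdot(1,\dots,1).
\end{equation}
In particular $\tilde R$ is finite over $R$, and the local cohomology of $\tilde R/R$ can be computed over $S$.

On $\PP^1\times\PP^m$ we have $\tilde R_k=H^0(\OO(4nk,k))/G\cdot H^0(\OO(4nk-2n,k-D))$. So $X$ has dimension $m$, and its degree is at most the intersection number $(2n,D)\cdot(4n,1)^m=2n+4nmD$. For $k\geq D$ the two line bundles have no higher cohomology, so all the local cohomology of $\tilde R$ vanishes in these degrees. By \eqref{quot}, $H^i_{S_+}(S/J)_k$ is then a direct summand of $H^{i+1}_{R_+}(R)_k$ for $k\geq D$. By hypothesis the regularity of $S/J$ is attained in such a degree. Hence $\reg(X)=\reg(R)+1\geq\reg(S/J)+2$.
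\end{proof}

From now on $K$ has characteristic $p>0$. To build suitable ideals we use the language of positive primitive formulas (cf.\ \cite{Pr}), in the following form.

\begin{definition}
A {\em system} over a $K$-algebra $\Lambda$ is a finite set of homogeneous linear equations over $\Lambda$. Its {\em size} is the number of equations plus the number of unknowns. Its {\em parameters} are the coefficients which are not in $\mathbb F_p$. A system with $j$ distinguished unknowns {\em defines} the submodule of $\Lambda^j$ formed by the values of these unknowns in all the solutions.
\end{definition}

By adding unknowns we may use polynomials in the parameters as coefficients. The increase in size depends only on these polynomials and on the original size.

The next lemma is where the characteristic is used. It says that two parameters suffice to multiply by any prescribed number of $q$-th powers.

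\begin{lemma}\label{frob}
Let $A$ be a $K$-algebra, $\tau,\sigma$ a regular sequence in $A$, and $q$ a power of $p$. Let $y_0=1$ and $y_1,\dots,y_k\in A$, and put
$$\Phi=\sum_{j=0}^ky_j\tau^{k-j}\sigma^j,\qquad\qq=(\tau^q,\sigma^q).$$
Let $A'$ be the quotient of $A$ by an ideal contained in $\qq^{2k+3}$. For each $l\leq k$ there is a system over $A'$, of size depending only on $k$ and with parameters $(\tau\Phi)^q$ and $(\sigma\Phi)^q$, which defines a module $\Gamma_l\subseteq(A')^2$ such that
$$\{(f,y_l^qf):f\in A'\}\subseteq\Gamma_l\subseteq\{(f,g):g-y_l^qf\in\qq A'\}.$$
\end{lemma}
\begin{proof}
Put $\xi=\tau^q$ and $\zeta=\sigma^q$. The associated graded ring of $\qq$ is a polynomial ring over $A/\qq$ in the classes of $\xi$ and $\zeta$. We have $\Phi^q=\sum_jy_j^q\xi^{k-j}\zeta^j$. The class of this element in degree $k$ is monic in $\xi$, so it is a non-zerodivisor.

Call $h=(h_0,\dots,h_{k+1})\in(A')^{k+2}$ a {\em chain} if $(\sigma\Phi)^qh_j=(\tau\Phi)^qh_{j+1}$ for $0\leq j\leq k$. For example, $h_j=\eta\,\xi^{k+1-j}\zeta^j$ is a chain for every $\eta\in A'$. We claim that every chain has this form modulo $\qq^{k+2}$.

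Lift the $h_j$ to $A$, so that $\Phi^q(\zeta h_j-\xi h_{j+1})\in\qq^{2k+3}$. Let $n\leq k+1$ be maximal such that all the $h_j$ lie in $\qq^n$, and let $\bar h_j$ be their classes in degree $n$. Since $k+1+n<2k+3$, we get $\zeta\bar h_j=\xi\bar h_{j+1}$, whence $\zeta^j\bar h_0=\xi^j\bar h_j$ for all $j$. So $\xi^{k+1}$ divides $\bar h_0$. If $n\leq k$, all the $\bar h_j$ would vanish, contrary to the choice of $n$. Thus $n=k+1$, and the claim follows. The class of $\eta$ in $A/\qq$ is determined by the chain, and we call it the value of the chain.

Let $\Gamma_l$ consist of the pairs $(f,g)$ for which there are chains $h^{(0)},\dots,h^{(k)}$ and $\tilde h^{(0)},\dots,\tilde h^{(k)}$ with
$$(\tau\Phi)^qf=\sum_{j=0}^kh^{(j)}_j,\qquad(\tau\Phi)^qg=\sum_{j=0}^k\tilde h^{(j)}_j,\qquad\tilde h^{(0)}=h^{(l)}.$$
Comparing coefficients in $\qq^{k+1}/\qq^{k+2}$, we see that $h^{(l)}$ has value $y_l^qf$ and $\tilde h^{(0)}$ has value $g$. This proves the second inclusion. If $g=y_l^qf$, the equations are solved by the chains of the example above, with $\eta=y_j^qf$ and $\eta=y_j^qg$ respectively.
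\end{proof}

Fix $c\geq2$ and a power $L>7c$ of $p$. In what follows {\em bounded} means bounded in terms of $c$ and $L$. For a power $d$ of $p$ we set
$$a_2=b_2=d,\qquad a_{i+1}=b_i/L^2,\qquad b_{i+1}=a_ib_i/L^2,\qquad\nu=a_cb_c/L.$$
Up to positive factors independent of $d$, the numbers $a_i$, $b_i$ and $\nu$ equal $d^{F_{i-1}}$, $d^{F_i}$ and $d^{F_{c+1}}$. We take $d$ so large that, for $2\leq i\leq c$, the numbers $a_i,b_i$ are powers of $p$ with $L^2<a_i\leq b_i$. Let
\begin{gather*}
\Lambda_i=K[x_{i-1},\dots,x_c,y]/(x_{i-1}^{a_i},x_i^{b_i}),\\
\fa_i=(x_{i-1},\dots,x_c,y^\nu)\subset\Lambda_i.
\end{gather*}

\begin{proposition}\label{tower}
For $2\leq i\leq c$, the ideal $\fa_i$ is defined by a system over $\Lambda_i$ of bounded size with at most $7(c-i+1)$ parameters. Each parameter has the form $v^j$, where $v$ is a variable and $j\leq b_i$ is a power of $p$, possibly $1$.
\end{proposition}
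\begin{proof}
We use descending induction on $i$. We write
$$t=x_{i-1},\quad s=x_i,\quad a=a_i,\quad b=b_i,\quad\mu=b/a,\quad q=a/L.$$

For $i=c$ we use the mechanism of Caviglia's three-generated ideals (\cite{C}, Example 4.2.1). The quotient of $\Lambda_c$ by $(t-s^\mu y^b,t^q)$ is $K[s,y]/(s^b,s^{\mu q}y^{\nu})$, and $\mu q<b$. Hence
$$\fa_c=\big((t-s^\mu y^b,\,t^q):s^{\mu q}\big)+(t,s).$$
This is a definition by a system with the six parameters $t$, $s$, $s^\mu$, $y^b$, $t^q$, $s^{\mu q}$.

Now let $i<c$, and let $\mathcal S$ be the system for $\fa_{i+1}$. Put $z=x_{i+1}$, $a'=a_{i+1}$ and $b'=b_{i+1}$. Among $z^{b'}$ and the parameters of $\mathcal S$, consider those with exponent greater than $b$. None is a power of $s$, because $s^b=0$ in $\Lambda_{i+1}$. Since $q\leq b$ and $b'/q\leq b$, we can write them as $y_1^q,\dots,y_k^q$, where the $y_l$ are parameters of the form allowed for $\Lambda_i$. Note that $k+1\leq L$.

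\medskip\noindent{\em Two auxiliary rings.} Let $\sigma=z^b$, let $\tau$ be a new variable, and define $\Phi$ and $\qq$ as in Lemma \ref{frob}. Put
$$A=K[s,z,\dots,x_c,y][\tau]/(\tau\Phi-s^\mu).$$
As $\Phi$ does not involve $s$, the ring $A$ is free over $K[\tau,z,\dots,x_c,y]$. So $\tau,\sigma$ is a regular sequence in $A$. We consider
\begin{align*}
A'&=A/((\sigma\Phi)^a,(\tau\Phi)^a)\simeq\Lambda_i[\tau]/(\tau\Phi-s^\mu,\ \sigma\Phi-t),\\
A''&=A/(s^{a'},z^{b'})=\Lambda_{i+1}[\tau]/(\tau\Phi-s^\mu).
\end{align*}
The ideal defining $A'$ lies in $\qq^{L(k+1)}\subseteq\qq^{2k+3}$. So Lemma \ref{frob} applies, and its two parameters are $s^{\mu q}$ and $t^q$.

In $A$ we have $\tau^{k+1}\in(s^\mu,\sigma)$, and so $\tau^L,\sigma^L\in(s^\mu,\sigma)$. Raising to the power $q/L$, which is a power of $p$, we obtain
$$\qq\subseteq(s^{\mu q/L},\sigma^{q/L})=(s^{a'},z^{b'}).$$
Thus $A''$ is a quotient of $A'$ in which $\qq$ vanishes.

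\medskip\noindent{\em From $\Lambda_{i+1}$ to $A'$.} The polynomial $\tau\Phi-s^\mu$ is monic in $\tau$, so $A''$ is free over $\Lambda_{i+1}$. Hence $\mathcal S$, read over $A''$, defines $\fa_{i+1}A''$.

We rewrite $\mathcal S$ with unknowns in $A'$. First we add $s^{a'}f_1+z^{b'}f_2$ to each equation, with new unknowns $f_1,f_2$ each time. Then we replace each term $y_l^qf$ by a new unknown $g$, subject to $(f,g)\in\Gamma_l$. By the second inclusion of Lemma \ref{frob}, a solution of the new system maps to a solution of $\mathcal S$ in $A''$. By the first, every lift of a solution in $A''$ extends to a solution of the new system. So the new system defines the preimage of $\fa_{i+1}A''$ in $A'$.

Adding $\tau A'$ to this ideal, we obtain a system which defines the kernel $\fb$ of the map $A'\to K[y]/(y^\nu)$ sending $\tau$ and all the $x_j$ to $0$. The preimage of $\fb$ in $\Lambda_i$ is $\fa_i$.

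\medskip\noindent{\em From $A'$ to $\Lambda_i$.} The ring $\Lambda_i[\tau]/(\tau\Phi-s^\mu)$ is free over $\Lambda_i$ with basis $1,\tau,\dots,\tau^k$, and $A'$ is the cokernel of multiplication by $\sigma\Phi-t$ on it. The matrices of $\tau$ and of $\sigma\Phi-t$ have entries which are polynomials, depending only on $k$, in $t,s^\mu,\sigma,y_1,\dots,y_k$.

We write all unknowns and equations in this basis. The condition that the image of $f\in\Lambda_i$ lies in $\fb$ then becomes a system over $\Lambda_i$ of bounded size. Its parameters are those of $\mathcal S$ with exponent $\leq b$, the $y_l$, and $t$, $t^q$, $s^\mu$, $s^{\mu q}$, $s^{a'}$, $\sigma$. They have the required form, and their number has grown by at most $7$.
\end{proof}

\begin{theorem}\label{lower}
Let $K$ have characteristic $p>0$ and let $m\geq1$. There is $\varepsilon=\varepsilon(m,p)>0$ such that, for every $e\geq1$, some integral projective variety $X$ of dimension $m$ and degree $\leq e$ has
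$$\reg(X)\geq\varepsilon\,e^{F_m}.$$
\end{theorem}
\begin{proof}
For $m\leq2$ take a hypersurface. Let $m\geq3$ and $c=m-1$. We apply Proposition \ref{tower} with $i=2$, and add unknown multiples of $x_1^d$ and $x_2^d$ to each equation. This gives a matrix $\mathbf A$ and a vector $\mathbf b$ over $K[x_1,\dots,x_c,y]$, of bounded size and with entries of degree $\leq d$, such that
$$\{f:f\mathbf b\in\operatorname{Im}\mathbf A\}=(x_1,\dots,x_c,y^\nu).$$

Homogenize all entries to degree $d$ with a new variable. We are now over a polynomial ring $S$ in $m+1$ variables. Let $E_1$ be the module generated by the columns of $\mathbf A$, and let $E_2=E_1+S\mathbf b$. Then $E_2/E_1\simeq(S/I)(-d)$, where $I$ dehomogenizes to $(x_1,\dots,x_c,y^\nu)$. Setting $x_1=\dots=x_c=0$, we see that $I$ has a minimal generator of degree $\geq\nu$. Hence $\reg(E_2/E_1)\geq\nu+d-1$. So one of the modules $E_1,E_2$, which we call $E$, has regularity $\geq\nu+d-1$.

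We pass to a Bourbaki ideal of $E$ (cf.\ \cite{Bo}). The module $E$ is torsion-free of bounded rank $\rho$, and is generated by a bounded number of elements of degree $d$. It is free in codimension $1$, and $\rho-1$ general elements of $E_d$ are dependent only in codimension $\geq2$. The quotient of $E$ by the free submodule which they generate is therefore free in codimension $1$. By the depth lemma it is torsion-free.

Choose $\rho$ coordinates on which $E$ has rank $\rho$. Taking the determinant with the chosen $\rho-1$ elements gives an exact sequence
$$0\to S(-d)^{\rho-1}\to E\to J(D-d)\to0,$$
where $J$ is an ideal generated by a bounded number of forms of degree $D=\rho d$. It follows that $\reg(S/J)\geq\nu+D-2$.

For large $d$, Proposition \ref{transfer} now provides an integral variety of dimension $m$, degree $O(d)$ and regularity $\geq\nu$. The number $\nu$ is a fixed positive multiple of $d^{F_m}$. Since $d$ runs through all large powers of $p$, the theorem follows for a suitable $\varepsilon$.
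\end{proof}

Theorems \ref{upper} and \ref{lower} give the result announced in the introduction.

\begin{corollary}\label{golden}
Over every algebraically closed field, $\kappa_m\leq F_{m+1}$. In positive characteristic also $\kappa_m\geq F_m$, and $\kappa_m^{1/m}$ tends to $(1+\sqrt5)/2$.
\end{corollary}

\begin{example}
For varieties of dimension $4$, $5$ and $6$ with arbitrary singularities, \eqref{old} has exponents $16$, $32$ and $64$, while Theorem \ref{upper} gives $5$, $8$ and $13$. In dimension $10$ the exponent $1024$ is replaced by $89$, and no characteristic-free bound can have an exponent smaller than $55$.
\end{example}

\end{document}
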